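# Weak shock layers with physical viscosity satisfy the uniform Evans condition in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak extreme Lax shocks of symmetric hyperbolic–parabolic systems satisfy the uniform Evans condition in every dimension $d\ge2$, assuming genuine nonlinearity and Métivier's convexity condition. The viscosity may be degenerate and state dependent. The result covers the Navier–Stokes–Fourier equations with a general equation of state, and settles the small-amplitude problem posed by Humpherys, Lyng and Zumbrun. Combined with known conditional theorems, it gives nonlinear stability of weak planar shocks in $\mathbb R^d$ and the vanishing viscosity limit for weak curved shocks. We also exclude unstable and neutral modes of nonzero frequency for weak fast magnetohydrodynamic shocks.

## 1. Introduction

### 1.1. Previous results

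The general multidimensional theory of viscous shocks assumes a spectral hypothesis, the *uniform Evans condition*. Under it, Zumbrun [23] and Nguyen [18] proved nonlinear stability of planar shocks. Guès, Métivier, Williams and Zumbrun [7, 8] proved under the same hypothesis that curved Euler shocks are limits of Navier–Stokes solutions. For weak shocks, the following was known.

- Métivier [16] proved the inviscid analogue, the uniform Lopatinski condition.
- One-dimensional spectral stability was proved in [2, 12, 20].
- Freistühler and Szmolyan [3] proved multidimensional spectral stability for the artificial viscosity $\Delta$.
- For physical viscosity, the small-amplitude statement is asserted in the abstracts of [7, 23], but I know of no published proof. Humpherys, Lyng and Zumbrun [11] later checked the condition numerically for monatomic and diatomic ideal gases at Mach numbers above $1.035$. They listed the small-amplitude limit as an open problem [11, §1.2].
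- By energy methods, Wang and Wang [21] proved nonlinear stability of weak isentropic shocks on $\mathbb R\times\mathbb T^2$. The best whole-space result is that of Huang and Xu [10]. They treat the ideal polytropic gas with constant coefficients in $\mathbb R^3$, and obtain decay $(1+t)^{-1/4}$ for small data in $H^3\cap\dot H^{-1}$.
- The recent inviscid limit theorems [1, 22] concern planar shocks.

### 1.2. The main theorem

Consider, for $d\ge2$, a system with smooth coefficients near $w_0\in\mathbb R^n$:
$$
\partial_tf^0(w)+\sum_{j=1}^d\partial_jf^j(w)=\sum_{j,k=1}^d\partial_j\big(B^{jk}(w)\partial_kw\big).\tag{1}
$$
Put $A^j=df^j$. Our hypotheses are as follows.

- **(H1)** All $A^j(w)$ are symmetric, and $A^0(w)>0$.
- **(H2)** With $w=(w^I,w^{II})\in\mathbb R^{n-m}\times\mathbb R^m$, we have $B^{jk}=\operatorname{diag}(0,b^{jk})$. The symmetric part of $\sum\xi_j\xi_kb^{jk}(w_0)$ is positive definite for real $\xi\neq0$.
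- **(H3)** The smallest eigenvalue $\sigma(w)$ of $(A^0)^{-1}A^1$ is simple at $w_0$. Its eigenvector $r_0$ satisfies $r_0^{II}\ne0$ and $\Gamma:=d\sigma(w_0)r_0\neq0$.
- **(H4)** At $w_0$, the vectors $A^0r_0,A^2r_0,\dots,A^dr_0$ are linearly independent.
- **(H5)** At $w_0$, for real $\xi\ne0$, no eigenvector of $(A^0)^{-1}\sum\xi_jA^j$ has zero $II$-component.

Hypotheses (H1), (H2) and (H5) are the Kawashima–Shizuta structure in entropy variables [14]. Hypothesis (H4) says that the lowest characteristic root has a definite Hessian in the transverse frequencies, which is Métivier's convexity condition. We normalize $r_0^TA^0(w_0)r_0=1$ and $\Gamma>0$.

A *$\delta$-shock* is a triple $(w_-,w_+,s)$ with
$$
[f^1]=s[f^0],\qquad \sigma(w_+)<s<\sigma(w_-),\qquad |w_\pm-w_0|<\delta,
$$
where $[f]=f(w_+)-f(w_-)$. Shocks of the largest eigenvalue reduce to these by reflecting $x_1$.

We work in the frame of the shock, replacing $f^1$ by $f^1-sf^0$, and write $x=x_1$. A profile $\bar w(x)$ solves
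$$
B^{11}(\bar w)\bar w'=f^1(\bar w)-f^1(w_+),\qquad \bar w(\pm\infty)=w_\pm.\tag{2}
$$
Linearize (1) about $\bar w$ and consider modes $e^{\lambda t+i\eta\cdot(x_2,\dots,x_d)}W(x)$. With $D_1=\partial_x$ and $D_j=i\eta_j$ for $j\geq 2$, they satisfy
$$
\lambda A^0W+\sum_jD_j(A^jW)=\sum_jD_j\mathcal V^j,\qquad 
\mathcal V^j=\sum_kB^{jk}D_kW+(dB^{j1}\,W)\bar w'.\tag{3}
$$
All coefficients are evaluated at $\bar w$. The frequency $\zeta=(\lambda,\eta)$ ranges over
$$
\mathcal Z=\{\operatorname{Re}\lambda\ge0,\ \eta\in\mathbb R^{d-1}\}\setminus\{0\}.
$$

Equation (3) is a first-order system in $\mathbb C^{n+m}$ (see §6). Let $E^\pm(\zeta)$ be the spaces of values at $x=0$ of the solutions decaying at $\pm\infty$. Under (H5) their dimensions sum to $n+m$. The *Evans function* is $\mathcal D(\zeta)=|\det(E^+,E^-)|$, computed with orthonormal bases.

**Theorem 1.** *Assume (H1)–(H4). For sufficiently small $\delta$, every $\delta$-shock has a profile, unique up to translation among those staying near $w_0$, and the following hold.*

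*(a) For every $\zeta\in\mathcal Z$, equation (3) has no nonzero solution in $H^1(\mathbb R)$.*

*(b) If (H5) also holds, the uniform Evans condition is satisfied:*
$$
\mathcal D\neq0\ \text{ on }\mathcal Z,\qquad c|\zeta|\le \mathcal D(\zeta)\le C|\zeta|\ \text{ for small }\zeta\in\mathcal Z.
$$
*The constants depend on the shock, locally uniformly.*

Some restriction like extremality and (H4) is needed in (b). The Lopatinski determinant has zeros for scalar laws, where (H4) fails. It can also vanish for weak non-extreme shocks of convex modes [4].

### 1.3. Applications

Consider the Navier–Stokes–Fourier (NSF) equations with internal energy $e(\tau,S)$, where $\tau=1/\rho$. The pressure is $p=-e_\tau$ and the temperature is $T=e_S>0$. The viscous stress is $\alpha_1(\nabla\mathbf u+\nabla\mathbf u^T)+\alpha_2(\operatorname{div}\mathbf u)I$ and the heat flux is $-\alpha_3\nabla T$, with smooth $\alpha_i(\rho,T)$. Fix a compact set $\mathcal K$ of thermodynamic states on which
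$$
d^2e>0,\qquad p_{\tau\tau}\ne0,\qquad \alpha_1>0,\qquad 2\alpha_1+\alpha_2>0,\qquad\alpha_3>0.\tag{4}
$$
Below, *weak* means that the end states lie in $\mathcal K$ and the amplitude is below a positive threshold depending only on $\mathcal K$ and the equations.

**Corollary 2.** *Let $d\ge2$ and $k\ge\lfloor(d-1)/2\rfloor+4$. Every weak planar Lax shock of NSF is nonlinearly stable. If the initial perturbation $\varphi_0$ of the conserved variables is small in $L^1\cap H^k(\mathbb R^d)$, the solution is global and, for $2\le p\le\infty$,*
$$
\|\varphi(t)\|_{L^p}\le C(1+t)^{-\frac{d-1}2(1-\frac1p)}\|\varphi_0\|_{L^1\cap H^k},\qquad
\|\varphi(t)\|_{H^k}\le C(1+t)^{-\frac{d-1}4}\|\varphi_0\|_{L^1\cap H^k}.
$$

Compared with [10], this adds the dimension $d=2$, general equations of state and variable coefficients. In $\mathbb R^3$ it gives the faster rates $t^{-1/2}$ in $H^k$ and $t^{-1}$ in $L^\infty$. On the other hand, [10] allows a larger class of data, with a smallness threshold independent of the amplitude.

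**Corollary 3.** *Consider a curved shock-front solution of the Euler equations in the class treated in [7, 8]. Thus it is sufficiently smooth on each side of a front $x_1=\psi(t,x_2,\dots,x_d)$, and its traces and $d\psi$ are constant outside a compact set. Suppose that its states lie in $\mathcal K$ and that its jump is everywhere a weak Lax shock. Then it is the limit as $\nu\to0$ of exact solutions of NSF with coefficients $\nu\alpha_i$. The convergence holds on a time interval independent of $\nu$, in $L^2_{\rm loc}$ and locally uniformly away from the front.*

**Theorem 4.** *Consider three-dimensional compressible magnetohydrodynamics (MHD) with (4), positive resistivity and magnetic field $\mathbf H$. Fix a downstream state at which the fast mode is genuinely nonlinear and its speed satisfies $\rho c_f^2>H_1^2$. Then sufficiently weak fast shocks have no nonzero $H^1$ mode with $\zeta\in\mathcal Z$ and divergence-free magnetic perturbation.*

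The inequality $\rho c_f^2>H_1^2$ is automatic unless $\mathbf H$ is normal to the shock. The field need not be small. For MHD we claim only this spectral statement.

### 1.4. Method

We start from the idea that Han [9] uses to construct Navier–Stokes–Fourier–Korteweg profiles. The shock strength $\varepsilon$ is a singular parameter, $z=\varepsilon x$ is the slow variable, and the problem collapses to one slow amplitude, uniformly in the end states. We apply this reduction to both (2) and (3). Slow–fast analysis of shock eigenvalue problems goes back to [2, 3, 20].

There are two obstacles. First, the frequencies are not confined to a compact set. We therefore carry out the reduction of (3) by a weighted estimate valid at all frequencies (§3). The weight is in the spirit of Goodman [6] and Kang–Vasseur [13].

Second, eigenfunctions might accumulate at the translation mode. We exclude this by testing against one exact adjoint mode of the downstream state (§5). This step needs no Kreiss symmetrizer and no assumption on the multiplicities of the other characteristics.

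## 2. The profile

Unless stated otherwise, constants are independent of the shock and of $\zeta$, and $o(1)$ refers to $\delta\to0$. Subscripts $\pm$ denote evaluation at $w_\pm$.

Let $\varepsilon=s-\sigma(w_+)>0$. Lax's description of the shock curve gives
$$
w_--w_+=\frac{2\varepsilon}\Gamma r_0+o(\varepsilon),\qquad \sigma(w_-)-s=\varepsilon+o(\varepsilon).\tag{5}
$$
Let $r=r_0+o(1)$ be the eigenvector for $\sigma(w_+)$ with $r^TA^0_+r=1$.

For $j\ge2$, replace $f^j$ by $f^j-(r^TA_+^jr)f^0$. This change of frame adds a purely imaginary linear function of $\eta$ to $\lambda$, so it does not affect Theorem 1. Write $A=A^1$ and $A^\eta=\sum_{j\ge2}\eta_jA^j$ for the shifted matrices. Then
$$
A_+r=-\varepsilon A^0_+r,\qquad r^TA^\eta_+r=0.\tag{6}
$$

A subscript $*$ denotes the limit of a coefficient as $\delta\to0$. The matrix $A_*$ is nonnegative with kernel $\mathbb Rr_0$. Let $A_\perp>0$ be its restriction to $r_0^\perp$. By (6), the vector $g(\kappa):=A_*^\kappa r_0$ lies in $r_0^\perp$. By (H4),
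$$
Q(\kappa):=g(\kappa)^TA_\perp^{-1}g(\kappa)>0\qquad\text{for }\kappa\in\mathbb R^{d-1}\setminus\{0\}.\tag{7}
$$
Finally, set
$$
\beta=r_0^TB^{11}(w_0)r_0>0,\qquad q(z)=-\tanh\frac z{2\beta}.
$$

**Lemma 5.** *For small $\delta$ there is a profile near $w_0$, unique up to translation. After a translation, and with $z=\varepsilon x$,*
$$
|\bar w_z|\le C\varepsilon e^{-c_0|z|},\qquad |\bar w-w_\pm|\le C\varepsilon e^{-c_0|z|}\quad(\pm z\ge0).\tag{8}
$$
*Moreover $\varepsilon^{-1}r^TA(\bar w)r\to q(z)$ locally uniformly. As an ODE for $w^{II}$, equation (2) has a hyperbolic source at $w_-$, and at $w_+$ it has a hyperbolic equilibrium with one stable direction.*

Existence goes back to Pego [19]. We use the frozen parameters and the factorization of [9] to obtain the uniform bounds.

*Proof.* Since $r_0^{II}\ne0$, the $(I,I)$ block of $A_*$ is positive definite. The first $n-m$ equations of (2) are algebraic and therefore determine $w^I$. What remains is an ODE in $\mathbb R^m$ with parameters $(w_+,s)$.

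Its linearization at the base point is $b^{-1}\Sigma$. Here $b=b^{11}(w_0)$, and the Schur complement $\Sigma$ of $A_*$ is symmetric and nonnegative with kernel $\mathbb Rr_0^{II}$. The eigenvalue $0$ is algebraically simple, because $\Sigma e=br_0^{II}$ would imply $\beta=0$. If $\Sigma e=\mu be$ with $e\ne0$ and $\mu\ne0$, then $0<e^*\Sigma e=\mu\,e^*be$. Hence $\operatorname{Re}\mu>0$.

Adjoin the equations $w_+'=0$ and $s'=0$. The center manifold theorem gives, for each parameter value, a locally invariant curve $w(y)$ containing all orbits that stay near $w_0$. On it the flow is $y'=h(y)$. Both $w$ and $h$ are $C^3$ jointly in $y$ and the parameters.

At the base parameters, $w(y)=w_0+yr_0+O(y^2)$ and $h(y)=O(y^2)$. Differentiating the eigenvalue relation gives $r_0^Td^2f^1_*(r_0,r_0)=\Gamma$. Multiplying (2) by $r_0^T$ therefore gives $\beta h(y)=\frac12\Gamma y^2+O(y^3)$ at the base parameters.

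For a $\delta$-shock, both end states lie on the curve, say $w_\pm=w(y_\pm)$. By (5), $y_--y_+=2\varepsilon/\Gamma+o(\varepsilon)$. Since $h(y_\pm)=0$, on $[y_+,y_-]$ we have
$$
h(y)=\Big(\frac\Gamma{2\beta}+o(1)\Big)(y-y_-)(y-y_+).
$$
Write $y=\frac12(y_-+y_+)+\frac12(y_--y_+)\omega$ with $\omega(0)=0$. Then
$$
2\beta\omega_z=(1+o(1))(\omega^2-1).
$$
This gives the profile, the bounds (8), and $\omega\to q$. By (6),
$$
\varepsilon^{-1}r^TA(\bar w)r=-1+\varepsilon^{-1}\Gamma(y-y_+)+o(1)=\omega+o(1).
$$
Finally, $h'(y_-)>0>h'(y_+)$, and the other $m-1$ eigenvalues remain in the right half-plane. ∎

By (6), (8) and the symmetry of $A_+$, uniformly in $z$,
$$
Ar=O(\varepsilon),\qquad r^TA=O(\varepsilon),\qquad r^TA^\kappa r=O(\varepsilon|\kappa|).\tag{9}
$$

## 3. An estimate valid at all frequencies

Set
$$
\Lambda=\varepsilon^{-2}\lambda,\qquad\kappa=\varepsilon^{-3/2}\eta,\qquad N=|\Lambda|+|\kappa|.
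$$
Let $\nabla_1=\partial_z$ and $\nabla_j=i\sqrt\varepsilon\,\kappa_j$ for $j\ge2$. Dividing (3) by $\varepsilon^2$ gives
$$
\Lambda A^0W+\varepsilon^{-1}(AW)_z+i\varepsilon^{-1/2}A^\kappa W=\sum_j\nabla_j\Pi^j,\qquad \Pi^j=\sum_kB^{jk}\nabla_kW+C^jW.\tag{10}
$$
Here $|C^j|\le C\varepsilon e^{-c_0|z|}$, and $\Pi^j$ has zero $I$-component. In §§3–5, integrals are taken in $z$.

Decompose
$$
W=ur+\sqrt\varepsilon\,v,\qquad u=\frac{(r^{II})^TW^{II}}{|r^{II}|^2}.
$$
The amplitude $u$ depends only on the parabolic components, so the degenerate viscosity controls $u_z$.

**Lemma 6.** *There are $\theta\in(0,c_0/2]$ and $C$ such that, for small $\delta$, every $H^1$ solution of (10) with $\operatorname{Re}\Lambda\ge0$ satisfies*
$$
\int(1+e^{-\theta z})|\nabla W^{II}|^2+\int e^{-\theta z}\big(|v|^2+|W|^2\big)\le C\int e^{-\theta|z|}|W|^2.\tag{11}
$$

*Proof.* The matrix $A_++\varepsilon A^0_+$ is nonnegative with kernel spanned by $r$, and its other eigenvalues are bounded below. The vector $v$ lies in a hyperplane uniformly transverse to $r$. Since $A=A_++O(\varepsilon)$,
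$$
\varepsilon^{-1}W^*AW\ge c|v|^2-C|W|^2\qquad\text{for all }z.
$$
By (5), $A_-\ge c\varepsilon I$. By (8), there is a fixed $M$ such that $\varepsilon^{-1}W^*AW\ge c|W|^2$ for $z\le-M$. Taking a convex combination of the two bounds on that half-line, we get
$$
\varepsilon^{-1}W^*AW\ge c_1(|v|^2+|W|^2)-C\,\mathbf 1_{z\ge-M}|W|^2.\tag{12}
$$

Let $0<\theta\le\min(1,c_0/2)$ and $a(z)=1+e^{-\theta\max(z,-R)}$ with $R>0$. This weight is bounded and Lipschitz. It satisfies $-\theta a\le a_z\le0$ and $ae^{-c_0|z|}\le2e^{-\theta|z|}$. Write $I_W=\int e^{-\theta|z|}|W|^2$. Until $\theta$ is fixed, constants are independent of $\theta$ and $R$.

Pair (10) with $aW$ and take real parts. The $\Lambda$ term is nonnegative, and the $A^\kappa$ term vanishes by symmetry. By (8) and (12), the transport term is
$$
\frac1{2\varepsilon}\int\big(|a_z|W^*AW+aW^*A_zW\big)\ge\frac{c_1}2\int|a_z|(|v|^2+|W|^2)-CI_W.
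$$

For the viscous term, put $Z=\sqrt a\,W^{II}$. Plancherel's theorem, (H2), and $b^{jk}(\bar w)=b^{jk}(w_0)+o(1)$ give
$$
\operatorname{Re}\sum_{j,k}\int(\nabla_jZ)^*b^{jk}\nabla_kZ\ge c\int|\nabla Z|^2.
$$
Both $\sqrt a\,\nabla W^{II}$ and $a^{-1/2}\nabla(aW^{II})$ differ from $\nabla Z$ by at most $|a_z|a^{-1/2}|W|$. Also $a_z^2/a\le\theta|a_z|$. Young's inequality therefore yields
$$
\operatorname{Re}\sum_j\int(\nabla_j(aW))^*\Pi^j\ge c\int a|\nabla W^{II}|^2-C\theta\int|a_z||W|^2-CI_W.
$$
The sum of the transport and viscous terms is at most zero. Fix $\theta$ with $C\theta\le c_1/4$, and let $R\to\infty$ by monotone convergence. ∎

## 4. The slow limit

Suppose that Theorem 1(a) is false. Then there is a sequence of shocks with $\delta\to0$, frequencies $\zeta\in\mathcal Z$, and solutions $W$ of (10) with
$$
\int e^{-\theta|z|}|W|^2=1.
$$
We omit the sequence index and pass to subsequences freely.

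**Compactness.** By (11), $u_z$ is bounded in $L^2$ and $u$ is bounded in $L^2(e^{-\theta z}dz)$. Hence $|u|\le C(1+|z|^{1/2})$. We may assume that $u\to U$ locally uniformly, and that $(u,v)\rightharpoonup(U,V)$ in $L^2(e^{-\theta z}dz)$.

By dominated convergence and the bound on $v$, we have $W\to Ur_0$ strongly in $L^2(e^{-\theta|z|}dz)$. Thus
$$
U\not\equiv0,\qquad |U|\le C(1+|z|^{1/2}),\qquad\int e^{-\theta z}|U|^2<\infty.\tag{13}
$$
Estimate (11) also shows that the $\Pi^j$ are bounded in $L^2_{\rm loc}$ and that $\varepsilon|\kappa|^2\int|u|^2\le C$. Since $U\not\equiv0$, the quantity $\sqrt\varepsilon|\kappa|$ is bounded.

Multiplying (10) by $\sqrt\varepsilon$ gives
$$
\sqrt\varepsilon\Lambda A^0W+(Av+\varepsilon^{-1/2}uAr)_z+iA^\kappa W=\sqrt\varepsilon\sum_j\nabla_j\Pi^j.\tag{14}
$$
The right side tends to zero in distributions. Multiplying (10) by $r^T$ and using (9) gives
$$
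\Lambda r^TA^0W+\big(\varepsilon^{-1}r^TAW-r^T\Pi^1\big)_z+ir^TA^\kappa v=O(\sqrt\varepsilon|\kappa|)\quad\text{in }L^2_{\rm loc}.\tag{15}
$$
By (9) and Lemma 5, we have $\varepsilon^{-1/2}uAr\to0$ and $\varepsilon^{-1}r^TAW\to qU$ in $L^2_{\rm loc}$.

**The scaled frequencies are bounded.** Suppose $N\to\infty$ and $(\Lambda,\kappa)/N\to(\hat\Lambda,\hat\kappa)$. Dividing (14) by $N$ gives $g(\hat\kappa)U=0$ in the limit, so $\hat\kappa=0$ by (7). Dividing (15) by $N$ then gives $\hat\Lambda U=0$. This contradicts $|\hat\Lambda|+|\hat\kappa|=1$.

**The limit equation.** We may therefore assume $(\Lambda,\kappa)\to(\Lambda_0,\kappa_0)$, with $\operatorname{Re}\Lambda_0\ge0$. Put $g=g(\kappa_0)$ and $Q=Q(\kappa_0)$. Since $W_z^{II}\rightharpoonup U_zr_0^{II}$ in $L^2$, we have $r^T\Pi^1\rightharpoonup\beta U_z$ locally. The limits of (14) and (15) are
$$
A_*V_z+igU=0,\qquad \Lambda_0U+(qU-\beta U_z)_z+ig^TV=0.
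$$
Set $X=ig^TV$ and $F=\beta U_z-qU$. Multiplying the first equation by $(A_\perp^{-1}g)^T$, we obtain
$$
\beta U_z=qU+F,\qquad F_z=\Lambda_0U+X,\qquad X_z=QU.\tag{16}
$$
This is the linearized viscous transonic small-disturbance (Zabolotskaya–Khokhlov) equation. By (13), the functions $U,F,X$ grow at most polynomially. If $Q=0$, then $\kappa_0=0$ and $X=0$.

**Lemma 7.** *We have $(\Lambda_0,\kappa_0)=0$ and $U=\gamma q_z$ for some $\gamma\ne0$.*

*Proof.* Suppose $Q>0$. At $z=\pm\infty$ the characteristic polynomial of (16) is
$$
\beta\mu^3\pm\mu^2-\Lambda_0\mu-Q.
$$
At $\mu=i\xi$ its imaginary part is $-\xi(\beta\xi^2+\operatorname{Re}\Lambda_0)$. This vanishes only at $\xi=0$, which is not a root. So (16) has exponential dichotomies on both half-lines, and polynomially bounded solutions decay exponentially.

Put $\phi=X/Q$ and $\psi=(F-\Lambda_0\phi)/Q$. Then $\phi_z=U$, $\psi_z=\phi$, and
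$$
\beta\phi_{zz}=q\phi_z+\Lambda_0\phi+Q\psi.\tag{17}
$$

Suppose instead that $Q=0$ and $\Lambda_0\ne0$. The system for $(U,F)$ has characteristic polynomials $\beta\mu^2\pm\mu-\Lambda_0$, which again have no imaginary roots. So $\phi=F/\Lambda_0$ decays exponentially, $\phi_z=U$, and (17) holds without its last term.

In both cases we use the antiderivative estimate of [6, 15]. Multiply (17) by $\bar\phi$, integrate, and take real parts. In the first case the last term drops out because $\operatorname{Re}\int\psi\bar\psi_z=0$. We get
$$
\beta\int|\phi_z|^2+\frac12\int|q_z||\phi|^2+\operatorname{Re}\Lambda_0\int|\phi|^2=0.
$$
Hence $U=0$, contradicting (13).

Therefore $\Lambda_0=0$, $\kappa_0=0$, and $F$ is constant. Since $q(-\infty)=1$, every solution of $\beta U_z=qU+F$ tends to $-F$ at $-\infty$. The last bound in (13) forces $F=0$. Since $\beta q_{zz}=qq_z$, it follows that $U=\gamma q_z$. ∎

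## 5. Excluding the translation mode

Our sequence now satisfies $0<N\to0$. Define the downstream symbol
$$
P(\mu)=\lambda A^0_++\mu A_++iA^\eta_+-\sum_{j,k}d_jd_kB_+^{jk},\qquad (d_1,\dots,d_d)=(\mu,i\eta).
$$
The next lemma concerns arbitrary shocks and frequencies, not only our sequence.

**Lemma 8.** *There are $K,N_0>0$ with the following property. If $\delta$ is small, $\zeta\in\mathcal Z$ and $N\le N_0$, then $\det P$ has a root $\mu$ with*
$$
\operatorname{Re}\mu\ge0,\qquad K^{-1}\varepsilon N\le|\mu|\le K\varepsilon N.\tag{18}
$$
*In particular, $|\zeta|\le C\sqrt\varepsilon\,|\mu|$.*

*Proof.* Arguing by contradiction, it suffices to show that every sequence with $\delta,N\to0$ has a subsequence on which (18) holds for some fixed $K$. Assume $(\Lambda,\kappa)/N\to(\hat\Lambda,\hat\kappa)$.

For $t\in[0,1]$, let $P_t$ be $P$ with $\lambda$ replaced by $\lambda+t\varepsilon^2N$. For bounded $\omega\in\mathbb C$,
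$$
\frac{P_t(\varepsilon N\omega)}{\varepsilon N}=\varepsilon\Big(\frac\Lambda N+t\Big)A^0_++\omega A_++i\sqrt\varepsilon A_+^{\kappa/N}+O(\varepsilon N).
$$
Let $\Xi$ be the matrix whose columns are $\varepsilon^{-1/2}r$ and a fixed orthonormal basis of $r_0^\perp$. By (6),
$$
\Xi^T\frac{P_t(\varepsilon N\omega)}{\varepsilon N}\Xi\longrightarrow
\begin{pmatrix}\hat\Lambda+t-\omega&ig(\hat\kappa)^T\\ ig(\hat\kappa)&\omega A_\perp\end{pmatrix},
$$
uniformly in $t$ and locally uniformly in $\omega$. The determinant of the limit is
$$
-\det A_\perp\;\omega^{n-2}\big(\omega^2-(\hat\Lambda+t)\omega-Q(\hat\kappa)\big).\tag{19}
$$

The nonzero roots of (19), for all $t\in[0,1]$, lie in one annulus $2/K\le|\omega|\le K/2$. Indeed, if $\hat\kappa\ne0$, the roots of the quadratic are bounded and have the fixed nonzero product $-Q(\hat\kappa)$. If $\hat\kappa=0$, the only nonzero root is $\hat\Lambda+t$, whose modulus lies in $[1,2]$.

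Let $\Omega=\{\operatorname{Re}\omega>0,\ K^{-1}<|\omega|<K\}$. Far along the sequence, $\det P_t(\varepsilon N\omega)$ has no zeros on the two arcs of $\partial\Omega$, for any $t\in[0,1]$. For $t>0$ it has none on the imaginary axis, because there the Hermitian part of $P_t$ is positive definite by (H1) and (H2). Hence the number of zeros in $\Omega$ is constant for $t\in(0,1]$.

At $t=1$, the sum of the roots of the quadratic in (19) has positive real part, so one of them lies in $\Omega$. By Hurwitz's theorem the number of zeros is therefore positive. Letting $t\downarrow0$ gives a zero of $\det P(\varepsilon N\omega)$ in $\overline\Omega$.

The last assertion follows from $|\zeta|\le\varepsilon^{3/2}N$. ∎

**Proof of Theorem 1(a).** For our sequence, take $\mu$ from Lemma 8 and $\ell\neq0$ with $\ell^TP(\mu)=0$. Dividing by $\mu$ gives $\ell^TA_+=O(\sqrt\varepsilon)|\ell|$. We can therefore normalize so that $\ell\to r_0$.

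Put $\tilde\mu=\mu/\varepsilon$. Then $\operatorname{Re}\tilde\mu\ge0$, $|\tilde\mu|\ge N/K$, and $\tilde\mu\to0$. In particular $|\tilde\mu|\le\theta/4$ eventually.

Write each coefficient in (10) as its value at $+\infty$ plus a remainder. Test the equation against $\chi(z/R)e^{-\tilde\mu z}\ell^T$, where $\chi\in C_c^\infty$ equals $1$ near $0$. Since $\ell^TP(\mu)=0$, the constant-coefficient part leaves only terms containing derivatives of the cutoff.

The function $e^{-\tilde\mu z}(W,\nabla W^{II})$ lies in $L^2$. On $z>0$ this follows from $W\in H^1$, and on $z<0$ from (11). So, for each member of the sequence, all terms with derivatives of the cutoff are $O(R^{-1/2})$. Letting $R\to\infty$ gives
$$
\int e^{-\tilde\mu z}\ell^T\Big[\tilde\mu\frac{A-A_+}\varepsilon W+\Lambda(A^0-A^0_+)W+i\frac{A^\kappa-A^\kappa_+}{\sqrt\varepsilon}W-\sum_j\frac{d_j}\varepsilon\tilde\Pi^j\Big]dz=0,\tag{20}
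$$
where $\tilde\Pi^j=\sum_k(B^{jk}-B_+^{jk})\nabla_kW+C^jW$.

To bound this integral, note that every coefficient difference in (20), and every $C^j$, is $O(\varepsilon\min(1,e^{-c_0z}))$. Moreover,
$$
|e^{-\tilde\mu z}|\min(1,e^{-c_0z})\le \min(e^{-\theta z/4},e^{-c_0z})\in L^2(e^{\theta z}dz).\tag{21}
$$
By (11), the functions $W$, $v$ and $\nabla W^{II}$ are bounded in the dual space $L^2(e^{-\theta z}dz)$. So (20) converges absolutely.

Divide (20) by $\tilde\mu$. Since $N\le K|\tilde\mu|$ and $|d_j|\le C|\mu|$, the last three terms contribute $O(\varepsilon)$, $O(\sqrt\varepsilon)$ and $O(\varepsilon)$. In the first term, the part $\sqrt\varepsilon\,v$ of $W$ contributes $O(\sqrt\varepsilon)$. By Lemma 5, (21) and dominated convergence,
$$
e^{-\tilde\mu z}\varepsilon^{-1}\ell^T(A-A_+)r\longrightarrow q+1\quad\text{in }L^2(e^{\theta z}dz).
$$
Passing to the limit and using Lemma 7, we obtain
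$$
0=\int(q+1)U\,dz=\gamma\int(q+1)q_z\,dz=-2\gamma.
$$
This contradicts $\gamma\ne0$. ∎

## 6. Proof of Theorem 1(b)

Fix a $\delta$-shock and return to the variable $x$. We write $O_s$ for bounds whose constants may depend on this shock. They are locally uniform in the shock. The determinant expansion below follows Zumbrun and Serre [24].

**The first-order system.** Let $F=AW-\mathcal V^1$ and $Y=(F,W^{II})$. Since the $(I,I)$ block of $A$ is invertible, $F^I$ and $W^{II}$ determine $W^I$. Then $F^{II}$ determines $(W^{II})'$. Equation (3) reads
$$
F'=-(\lambda A^0+iA^\eta)W+\sum_{j\ge2}i\eta_j\mathcal V^j.\tag{22}
$$
Thus (3) is equivalent to a system $Y'=G(x,\zeta)Y$. The matrix $G$ is polynomial in $\zeta$ and converges exponentially to limits $G_\pm(\zeta)$.

For $\zeta\in\mathcal Z$, these limits have no imaginary eigenvalues. Indeed, let $e^{i\xi x}e$ with $e\neq0$ solve a limiting equation. If $(\xi,\eta)=0$, then $\lambda A^0_\pm e=0$ with $\lambda\ne0$, which is impossible. Otherwise, pairing with $e$ gives $\operatorname{Re}\lambda=0$ and $e^{II}=0$. Then $e$ is an eigenvector of the kind excluded by (H5), a condition that persists near $w_0$.

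So decaying solutions decay exponentially, and $\dim E^\pm$ is constant on the connected set $\mathcal Z$. By part (a), $E^+\cap E^-=\{0\}$.

**Slow and fast modes.** The kernel of $G_\pm(0)$ is $\{(F,(A_\pm^{-1}F)^{II}):F\in\mathbb C^n\}$. On the complementary space $\{0\}\times\mathbb C^m$, the matrix $G_\pm(0)$ is the linearized profile ODE. By Lemma 5, for small $\zeta$ there are $m$ fast modes decaying at $-\infty$ and one fast mode decaying at $+\infty$.

The kernel perturbs to a slow invariant subspace, which is a graph over $F$. By (22), on this subspace $F'=M_\pm(\zeta)F$, where
$$
M_\pm(\zeta)=-(\lambda A_\pm^0+iA_\pm^\eta)A_\pm^{-1}+O_s(|\zeta|^2).\tag{23}
$$
Take $\eta=0$ and small $\lambda>0$. The Lax inequalities show that $M_-$ has no eigenvalue in the right half-plane and that $M_+$ has exactly one. By connectedness, the same holds for all small $\zeta\in\mathcal Z$. Hence $\dim E^-=m$, $\dim E^+=n$, and $\mathcal D\ne0$ on $\mathcal Z$.

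**Expansion of the determinant.** We use the conjugation lemma [17]. For $\zeta$ near $0$, it provides invertible matrices $\mathcal T_\pm(x,\zeta)$ on $\pm x\ge0$ that carry solutions of $Y'=G_\pm Y$ to solutions of $Y'=GY$. They are smooth in $\zeta$, and $\mathcal T_\pm-I$ decays exponentially together with its $\zeta$-derivatives.

We obtain fast decaying solutions $Y_0$ on $x\ge0$ and $Y_1,\dots,Y_m$ on $x\le0$, with
$$
Y_i(x,\zeta)-Y_i(x,0)=O_s(|\zeta|e^{-c_s|x|}).
$$
At $\zeta=0$ their $F$-components are constant, hence zero. So $Y_1(0,0),\dots,Y_m(0,0)$ form a basis of $\{0\}\times\mathbb C^m$. Choose $Y_0$ and $Y_1$ so that at $\zeta=0$ both correspond to $W=\bar w'$. Then $Y_0-Y_1=O_s(|\zeta|)$ at $x=0$, which proves the upper bound on $\mathcal D$.

For $W=\bar w'$ and $\zeta=0$ we have $\mathcal V^j=(B^{j1}\bar w')'$, whose integral vanishes. Integrating (22) over the two half-lines therefore shows that the $F$-component of $Y_0-Y_1$ at $x=0$ is
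$$
J+O_s(|\zeta|^2),\qquad J=\lambda[f^0]+i\sum_{j\ge2}\eta_j[f^j].
$$

Let $F_1,\dots,F_{n-1}$ be an orthonormal basis of the stable subspace of $M_+(\zeta)$. The corresponding slow decaying solutions are bounded at $x=0$. Their $F$-components there are $F_i+O_s(|\zeta|)$, because $F$ is constant along solutions when $\zeta=0$.

Form the determinant at $x=0$ of $Y_0-Y_1$, these slow solutions, and $Y_1,\dots,Y_m$. After the first column is divided by $|\zeta|$, the matrix is bounded and is block triangular up to $O_s(|\zeta|)$. Since all the basis vectors are bounded,
$$
\mathcal D(\zeta)\ge c_s|\det(J,F_1,\dots,F_{n-1})|-O_s(|\zeta|^2)=c_s\frac{|\ell^TJ|}{|\ell|}-O_s(|\zeta|^2).\tag{24}
$$
Here $\ell^T$ is a left eigenvector of $M_+(\zeta)$ for its unstable eigenvalue, so it annihilates the $F_i$.

**The lower bound.** For small $\zeta$, Lemma 8 gives an eigenvalue $\mu=O_s(|\zeta|)$ of $G_+(\zeta)$ with $\operatorname{Re}\mu\ge0$. It must be the unstable eigenvalue of $M_+$. Thus $|\mu|\ge c\varepsilon^{-1/2}|\zeta|$, and (23) gives
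$$
\ell^T(\lambda A^0_++iA^\eta_++\mu A_+)=O_s(|\zeta|^2)|\ell|.
$$
If $|\zeta|$ is small enough, depending on the shock, this implies $\ell^TA_+=O(\sqrt\varepsilon)|\ell|$. We may then normalize $\ell=r+o(1)$. Since $[f^j]=A^j_+[w]+O(\varepsilon^2)$,
$$
\ell^TJ=-\mu\,\ell^TA_+[w]+O(\varepsilon^2|\zeta|)+O_s(|\zeta|^2).
$$
The Rankine–Hugoniot condition $[f^1]=0$ gives $A_+[w]=O(\varepsilon^2)$. Using (5) and (6),
$$
\ell^TA_+[w]=-\varepsilon\,r^TA^0_+[w]+o(\varepsilon^2)=\frac{2\varepsilon^2}\Gamma+o(\varepsilon^2).
$$
Therefore
$$
|\ell^TJ|\ge(c\varepsilon^{3/2}-C\varepsilon^2)|\zeta|-O_s(|\zeta|^2).
$$
Choose first $\delta$ and then $|\zeta|$ small. Inequality (24) completes the proof. ∎

## 7. Gas dynamics: proof of Corollaries 2 and 3

Use the entropy variables
$$
w=T^{-1}\big(e+p\tau-TS-\tfrac12|\mathbf u|^2,\ \mathbf u,\ -1\big),\qquad w^{II}=T^{-1}(\mathbf u,-1).
$$
In these variables NSF has the form (1), with (H1) and the block structure in (H2); see [14]. We denote variations by dots.

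- **(H2).** The quadratic form is
$$
T^{-1}\big(\alpha_1|\xi|^2|\dot{\mathbf u}|^2+(\alpha_1+\alpha_2)(\xi\cdot\dot{\mathbf u})^2\big)+T^{-2}\alpha_3|\xi|^2\dot T^2.
$$
It is positive definite by (4).
- **(H3).** The lowest speed is $u_1-c$, where $c$ is the sound speed. It is simple, and genuinely nonlinear because $p_{\tau\tau}\ne0$. In the variables $(\rho,\mathbf u,S)$ its eigenvector is $r=(\rho,-c\,\mathbf e_1,0)$, which has $\dot{\mathbf u}\ne0$.
- **(H4).** In the same variables, $(A^0)^{-1}A^jr=u_jr+(0,c^2\mathbf e_j,0)$ for $j\ge2$. These vectors and $r$ are independent.
- **(H5).** An eigenvector with $\dot{\mathbf u}=0$ and $\dot T=0$ satisfies $p_\rho(\rho,T)\dot\rho\,\xi=0$ by the momentum equation. Since $d^2e>0$ implies $p_\rho(\rho,T)>0$, it vanishes.

Rotations and Galilean transformations reduce every weak Lax shock to the setting of Theorem 1. Compactness of $\mathcal K$ gives a single amplitude threshold. The profiles are transversal connections because $w_-$ is a source, so they depend smoothly on the shock.

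*Corollary 2.* We apply Nguyen's theorem [18, §1, "Two-dimensional case or cases with (H5)"]. It gives the stated conclusion for Lax shocks in dimensions $d\ge2$ under three groups of assumptions.

1. The system satisfies his structural, multiplicity and glancing-set hypotheses. As recorded in [18, §1], these hold for gas dynamics, the last by rotational invariance.
2. The profile is a transversal connection, locally unique up to translation. This is Lemma 5.
3. The Evans function vanishes to exactly first order at $\zeta=0$ and has no zeros in $\mathcal Z$. This is Theorem 1(b). ∎

*Corollary 3.* The main theorem of [7] gives the stated convergence for NSF under two conditions; see also [8, Theorem 1.16 and Appendix A]. Each planar shock tangent to the front must have a viscous profile, and each such profile must satisfy the uniform Evans condition. Theorem 1 supplies both. ∎

## 8. MHD: proof of Theorem 4

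Conservative MHD does not satisfy (H1), so we use the divergence constraint. Let $w_0=w_+$ be the downstream state. Order the equations as mass, momentum, induction, energy. The entropy variables are those of §7 together with $\mathbf H/T$, which we include in $w^{II}$. By Godunov's symmetrization [5], the matrices
$$
df^j+\Phi\,dH_j,\qquad\Phi=(0,\mathbf H,\mathbf u,\mathbf u\cdot\mathbf H)^T,
$$
are symmetric.

**A modified system.** Let $\alpha_4>0$ be the resistivity. Add $\Phi(w_0)H_j$ to $f^j$. Add $\nabla(\alpha_4\operatorname{div}\mathbf H)$ and $\operatorname{div}(\alpha_4\mathbf H\operatorname{div}\mathbf H)$ to the right sides of the induction and energy equations, respectively. These changes affect neither divergence-free solutions nor their divergence-free linearized perturbations.

The modified system has the form (1). The magnetic part of its entropy dissipation is $\alpha_4T^{-1}(|\operatorname{curl}\mathbf H|^2+|\operatorname{div}\mathbf H|^2)$, so (H2) holds. Its Jacobians $A^j$ are symmetric at $w_0$, and
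$$
\tilde A^j=A^j+(\Phi(w)-\Phi(w_0))\,dH_j
$$
is symmetric for every $w$.

The characteristic speeds of $A^1$ and of $\tilde A^1$ are the seven MHD speeds, together with $u_1(w_0)$ and $u_1$ respectively. In both cases the lowest is $u_1-c_f$. It is simple because $c_f$ exceeds the Alfvén speed.

**Hypotheses (H3) and (H4).** At $w_0$, use the variables $(\rho,\mathbf u,\mathbf H,S)$ and the rest frame of the fluid. Put $\dot\pi=\dot p+\mathbf H\cdot\dot{\mathbf H}$. The first-order symbol $L(\xi)$ sends a variation to
$$
\Big(\rho\,\xi\cdot\dot{\mathbf u},\ \ \rho^{-1}\big(\dot\pi\,\xi-(\mathbf H\cdot\xi)\dot{\mathbf H}\big),\ \ (\xi\cdot\dot{\mathbf u})\mathbf H-(\mathbf H\cdot\xi)\dot{\mathbf u},\ \ 0\Big).
$$
The relation $L(\mathbf e_1)r_0=-c_fr_0$ gives $\dot S=\dot H_1=0$ and $\dot\pi=-\rho c_f\dot u_1$. If $\dot u_1=0$, it also gives
$$
\dot\rho=0,\qquad H_1\dot{\mathbf H}=\rho c_f\dot{\mathbf u},\qquad H_1\dot{\mathbf u}=c_f\dot{\mathbf H}.
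$$
Since $\rho c_f^2>H_1^2$, this would force $r_0=0$. Hence $\dot u_1\ne0$ and $\dot\pi\ne0$. In particular (H3) holds.

If (H4) failed, then $L(\eta)r_0=kr_0$ for some real $k$ and some nonzero $\eta\perp\mathbf e_1$. The vector $\xi=\eta+(k/c_f)\mathbf e_1\neq0$ would satisfy $L(\xi)r_0=0$. The first component gives $\xi\cdot\dot{\mathbf u}=0$. The third then gives $\mathbf H\cdot\xi=0$, and the second gives $\dot\pi=0$, a contradiction.

**The proof of Theorem 1(a) applies.** Lemma 5 uses symmetry only at $w_0=w_+$, so it gives a profile. On this profile,
$$
\alpha_4H_1'=(u_1(w_0)-s)(H_1-H_{1,+}),\qquad u_1(w_0)-s>0.
$$
Boundedness forces $H_1$ to be constant, so it is a profile of the original MHD equations.

In §§3–5, symmetry away from $w_+$ is used only in Lemma 6. A divergence-free mode satisfies $\sum_jD_j(dH_j(\bar w)W)=0$, and therefore
$$
\sum_jD_j(A^jW)=\sum_jD_j(\tilde A^jW)-(\Phi(\bar w))'\,dH_1(\bar w)W.
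$$
In the proof of Lemma 6 we may thus replace $A^j$ by $\tilde A^j$. This adds to (10) a term of size $O(e^{-c_0|z|}|W|)$, whose contribution is bounded by $CI_W$.

Inequality (12) holds for $\tilde A^1$, because $\tilde A^1_+=A_+$ and the lowest speed at $w_-$ is unchanged. So (11) holds, and §§4–5 apply without change. ∎

## References

1. G. Chen, J. Cheng, A. Vasseur, Y. Wang, *Uniqueness and stability of planar shock wave to 2D compressible Euler equations in the vanishing viscosity limit of compressible Navier–Stokes equations*, arXiv:2610.10341.
2. H. Freistühler, P. Szmolyan, *Spectral stability of small shock waves*, Arch. Ration. Mech. Anal. 164 (2002).
3. H. Freistühler, P. Szmolyan, *Spectral stability of small-amplitude viscous shock waves in several space dimensions*, Arch. Ration. Mech. Anal. 195 (2010).
4. H. Freistühler, P. Szmolyan, *The Lopatinski determinant of small shocks may vanish*, arXiv:1102.4279.
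5. S. K. Godunov, *Symmetric form of the equations of magnetohydrodynamics*, Numerical Methods for Mechanics of Continuum Medium (1972), in Russian.
6. J. Goodman, *Nonlinear asymptotic stability of viscous shock profiles for conservation laws*, Arch. Ration. Mech. Anal. 95 (1986).
7. O. Guès, G. Métivier, M. Williams, K. Zumbrun, *Navier–Stokes regularization of multidimensional Euler shocks*, Ann. Sci. École Norm. Sup. 39 (2006).
8. O. Guès, G. Métivier, M. Williams, K. Zumbrun, *Nonclassical multidimensional viscous and inviscid shocks*, Duke Math. J. 142 (2008); arXiv:math/0607066.
9. S. Han, *Existence and uniqueness of viscous-dispersive shock profiles for the Navier–Stokes–Fourier–Korteweg system*, arXiv:2610.16874.
10. F. Huang, L. Xu, *Nonlinear stability of planar shock waves for the Navier–Stokes–Fourier equations in $\mathbb R^3$*, arXiv:2611.11383.
11. J. Humpherys, G. Lyng, K. Zumbrun, *Multidimensional stability of large-amplitude Navier–Stokes shocks*, Arch. Ration. Mech. Anal. 226 (2017); arXiv:1603.03955.
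12. J. Humpherys, K. Zumbrun, *Spectral stability of small-amplitude shock profiles for dissipative symmetric hyperbolic–parabolic systems*, Z. Angew. Math. Phys. 53 (2002).
13. M.-J. Kang, A. Vasseur, *Contraction property for large perturbations of shocks of the barotropic Navier–Stokes system*, J. Eur. Math. Soc. 23 (2021).
14. S. Kawashima, Y. Shizuta, *On the normal form of the symmetric hyperbolic–parabolic systems associated with the conservation laws*, Tohoku Math. J. 40 (1988).
15. A. Matsumura, K. Nishihara, *On the stability of travelling wave solutions of a one-dimensional model system for compressible viscous gas*, Japan J. Appl. Math. 2 (1985).
16. G. Métivier, *Stability of multidimensional weak shocks*, Comm. Partial Differential Equations 15 (1990).
17. G. Métivier, K. Zumbrun, *Large viscous boundary layers for noncharacteristic nonlinear hyperbolic problems*, Mem. Amer. Math. Soc. 175 (2005).
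18. T. Nguyen, *Stability of multi-dimensional viscous shocks for symmetric systems with variable multiplicities*, Duke Math. J. 150 (2009); arXiv:0808.1307.
19. R. Pego, *Stable viscosities and shock profiles for conservation laws*, Trans. Amer. Math. Soc. 282 (1984).
20. R. Plaza, K. Zumbrun, *An Evans function approach to spectral stability of small-amplitude shock profiles*, Discrete Contin. Dyn. Syst. 10 (2004).
21. T. Wang, Y. Wang, *Nonlinear stability of planar viscous shock wave to three-dimensional compressible Navier–Stokes equations*, J. Eur. Math. Soc.
22. Yujie Wang, *Vanishing dissipation limit to planar Euler shock for the full compressible Navier–Stokes equations in $\mathbb R^3$*, arXiv:2611.21130.
23. K. Zumbrun, *Planar stability criteria for viscous shock waves of systems with real viscosity*, arXiv:math/0401054.
24. K. Zumbrun, D. Serre, *Viscous and inviscid stability of multidimensional planar shock fronts*, Indiana Univ. Math. J. 48 (1999).
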